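# Exactly Localized Traveling Waves in Periodically Modulated and Uniform One-dimensional Waveguide Arrays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a cubic discrete nonlinear Schrödinger lattice with periodically modulated couplings. Its traveling waves have previously been computed on finite rings, where they carry oscillatory tails except at critical parameter values. We prove that the infinite lattice has traveling waves with no tails at all. They decay exponentially and recur exactly, up to a shift, after an integer number of modulation periods. Such waves exist for a dense subset of an open parameter region. This region contains the reference parameters of the earlier computations and all sufficiently fast modulations, whatever their depth. The same argument applies to the standard unmodulated lattice, where it gives infinitely many exactly localized traveling waves at every speed between $0.2173$ times the maximal group velocity and that velocity. The proof cancels the radiation of two weak pulses. It uses a power balance and a degree argument, and needs no estimate of the exponentially small radiation amplitude.

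## I. Introduction

The discrete nonlinear Schrödinger (DNLS) equation is the basic model for light in arrays of Kerr waveguides [1]. Its standing waves are well understood. Motion is more delicate, since a moving pulse resonates with a linear wave and in general radiates. An exactly localized traveling wave must therefore be an embedded soliton [2].

For the uniform cubic lattice, numerical continuation gives pulses on an oscillatory background [3], and formal exponential asymptotics indicate that a single weak pulse radiates at every speed [4]. Approximate traveling waves are known rigorously to persist for long, finite times [5]. Near the maximal speed, Pelinovsky and Rothos [6] derived the third-order NLS equation as a normal form and identified its double-humped solitons as candidates for lattice waves. Those solitons had been found numerically and by formal asymptotics [7,8]. Persistence results for other discretizations rest on numerically checked hypotheses [9]. We know of no proof that the standard cubic lattice has an exactly localized traveling wave.

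Interest in moving lattice solitons has been renewed by nonlinear Thouless pumps, in which a slow periodic modulation of the couplings carries a soliton along the array [10–12]. Parker, Cuevas-Maraver, Kevrekidis and Aceves [13] studied such an array away from the adiabatic limit. On finite rings they computed waves that move three sites to the left per period, or three sites to the right every two periods. With the other parameters fixed, they found for each wave one modulation depth at which its oscillatory tails appear to vanish.

Here we prove that tail-free traveling waves exist in that model on the infinite lattice. They occur for a dense set of parameters in an open region, and at infinitely many speeds, including the two found in [13]. We also prove existence for the uniform lattice. Our waves are broad and weak, so they differ from the narrow waves of [13], and we make no claim about their stability.

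The idea that two pulses can cancel each other's radiation comes from [7,8,14], and our gluing is in the spirit of Lin's method [15]. Related theorems for saddle-center equilibria of ordinary differential equations start from a given homoclinic loop [16], leave small oscillations at infinity [17], or require an asymptotic formula for the exponentially small splitting [18,19]. The new step here is to use the unknown radiation amplitude itself to set the distance between the pulses. If that amplitude is zero, one pulse is already a solution. If it is not, a power balance and a degree argument produce a pair.

Section II sets up the model and states the results. Section III constructs the waves under a condition on the linear dispersion relation, and Section IV verifies that condition. Section V collects conclusions and open questions.

## II. Theoretical Setup

### A. Mathematical model

The model of [13] is

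$$i\frac{du_n}{dz}+J_n(z)u_{n+1}+J_{n-1}(z)u_{n-1}+g|u_n|^2u_n=0,\qquad n\in\mathbb Z,\tag{1}$$

$$J_n(z)=J_0+C\cos^2\Big(\frac{\pi z}{L}+\frac{4\pi n}{3}+\frac\pi6\Big),$$

with $g>0$. By rescaling we take $g=1$ and $L=2\pi$. This multiplies $J_0$ and $C$ by $L/2\pi$, so fast modulation corresponds to small $J_0$ and $C$. The reference values in [13] are $J_0=0.05$ and $C=0.4$.

### B. Moving frames and linear waves

For an integer $N\equiv1\pmod 3$, set

$$c=\frac{3}{2\pi N},\qquad q=\frac1{|c|},\qquad a=J_0+\frac C2,\qquad b=(-1)^{(N-1)/3}\,\frac C2,\tag{2}$$

and let $j(x)=a+b\cos qx$, which has period $p=2\pi/q$. Then $J_n(z)=j(n+cz+\tfrac12)$. Hence $u_n(z)=e^{i\omega z}\phi(n+cz)$ solves (1) when

$$(\omega-H)\phi=|\phi|^2\phi,\qquad H\phi=ic\phi'+j(x+\tfrac12)\phi(x+1)+j(x-\tfrac12)\phi(x-1).\tag{3}$$

Such a wave moves $3/N$ sites to the left per period. The speeds found in [13] correspond to $N=1$ and $N=-2$. If $C=0$, then (3) applies with any $c\ne0$ and any $q>0$.

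A *solitary wave* is a nonzero smooth solution of (3) that decays exponentially as $|x|\to\infty$. Its conserved power $\sum_n|u_n|^2$ equals $\int|\phi|^2$. If $\omega$ is rational and (2) holds, then $u_n(z+2\pi l)=u_{n+3l/N}(z)$ for a suitable positive multiple $l$ of $N$. The wave is then a true coherent structure in the sense of [13], with no phase factor.

The Bloch operator $H(k)=e^{-ikx}He^{ikx}$ acts on $p$-periodic functions. It has compact resolvent and is self-adjoint for real $k$. On Fourier coefficients, with $k_l=k+lq$,

$$(H(k)v)_l=(2a\cos k_l-ck_l)v_l+b\cos(k_l+\tfrac q2)v_{l+1}+b\cos(k_l-\tfrac q2)v_{l-1}.\tag{4}$$

**Definition.** The triple $(a,b,\omega_0)$ is *admissible* if $\omega_0$ is an eigenvalue of $H(k)$ for exactly two real values $k_0,k_1$ modulo $q$, it is simple at both, and the corresponding eigenvalue branches satisfy

$$\Lambda_0'(k_0)=0,\qquad\Lambda_0''(k_0)<0,\qquad\Lambda_1'(k_1)\neq0.$$

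We write $\Delta=k_1-k_0$.

Thus $k_0$ is the carrier wavenumber of a weak pulse, and $k_1$ is the only wavenumber into which it can radiate. By analytic perturbation theory [20], the admissible triples form an analytic surface that is locally a graph over the $(a,b)$-plane. On it, $\Delta$ is locally analytic.

For $b=0$ and $a$ slightly larger than $|c|/2$, the local maximum of $2a\cos k-ck$ nearest to $k=0$ is admissible (Section IV A). Let $\mathcal A_N$ be the connected component of the surface that contains these triples. Its projection $\Omega_N$ to the $(J_0,C)$-plane is open.

### C. Main results

**Theorem 1 (modulated array).** *Let $N\equiv1\pmod3$ and $P>0$. The pairs $(J_0,C)$ for which (3) has a solitary wave with rational $\omega$ and power less than $P$ are dense in $\Omega_N$. Moreover:*

*(a) $\Omega_1$ contains the point $(J_0,C)=(0.05,\,0.4)$.*

*(b) There is $a_*>0$ such that every pair $J_0,C\ge0$ with $0<J_0+C/2<a_*$ lies in $\Omega_N$ for some $N>0$ and also for some $N<0$.*

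Let $s_*=0.2172\ldots$ be the root in $(0,1)$ of $\sqrt{1-s^2}+s\arcsin s=3\pi s/2$.

**Theorem 2 (uniform array).** *Let $C=0$ and $J_0>0$. For every $c$ with $2J_0s_*<|c|<2J_0$, equation (3) has infinitely many solitary waves, with powers tending to zero.*

Both follow from the next result, in which $c\neq0$ and $q$ are fixed.

**Theorem 3.** *Let $a,b,\omega_0,\omega$ be continuous functions of $(t,\mu)\in[0,1]^2$, with $(a,b,\omega_0)$ admissible, $\omega=\omega_0$ for $t=0$, and $\omega>\omega_0$ for $t>0$. Suppose that either*

*(i) a continuous choice of $\Delta$ has $\Delta(0,0)\ne\Delta(0,1)$, or*

*(ii) $b\equiv0$.*

*Then (3) has a solitary wave at points $(t,\mu)$ with arbitrarily small $t>0$. It consists of one or two pulses with sech envelope, and its power is $O(\sqrt{\omega-\omega_0})$.*

## III. Moving Coherent Structures

This section proves Theorem 3. The constants in $\lesssim$ and $O(\cdot)$ are uniform in all parameters, and $o(1)$ tends to zero uniformly with $\omega-\omega_0$. Replacing $(x,c)$ by $(-x,-c)$ if necessary, we assume $\Lambda_1'(k_1)>0$.

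We call $d>0$ a *period* if $j(\cdot+d)=j$. When $b=0$, every $d>0$ is a period. We use the notation

$$Rf(x)=\overline{f(-x)},\qquad\langle f,h\rangle=\operatorname{Re}\!\int f\bar h,\qquad\mathcal N(\Phi)=|\Phi|^2\Phi .$$

The operator $H$ commutes with $R$. The real-linear derivative $\mathcal N'(\Phi)h=2|\Phi|^2h+\Phi^2\bar h$ is symmetric for $\langle\cdot,\cdot\rangle$.

### A. Rescaled integral equation

**Lemma 1.** *For small $\omega-\omega_0>0$ there are real numbers $\epsilon\asymp\sqrt{\omega-\omega_0}$, $\alpha\asymp1$, $\nu\asymp1$, $k_*$ and $\Delta_*=\Delta+o(1)$, uniformly bounded functions $w,\psi$, and a kernel $K$ with the following properties.*

*(a) $Rw=w$, $R\psi=\psi$, and $|w|^4$ has mean one. For every period $d$, $w(X+\epsilon d)=w(X)$ and $\psi(X+\epsilon d)=e^{i\Delta_*d}\psi(X)$.*

*(b) $K$ is Hermitian and commutes with $R$ and with translation by $\epsilon d$. Moreover,*

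$$|K-K_0|\lesssim\epsilon e^{-|X-Y|},\qquad K_0(X,Y)=\tfrac12w(X)\overline{w(Y)}e^{-|X-Y|}.$$

*(c) Let $Vf(X)=i\epsilon\nu\,\psi(X)\int_X^\infty\bar\psi f$. If $f\in L^1$, $\Phi=(K+V)f$ and $f=\mathcal N(\Phi)$, then $\phi(x)=\alpha\epsilon e^{ik_*x}\Phi(\epsilon x)$ is a smooth solution of (3).*

*Proof.* Let $\tilde r_k(x,y)$ be the periodic kernel of $(\omega-H(k))^{-1}$. Write $\omega-H(k)=G_0^{-1}-W$, where $G_0=(i-ic\partial_x)^{-1}$ and $W$ is bounded on $L^2$. Then

$$(\omega-H(k))^{-1}=G_0+G_0\big[W+W(\omega-H(k))^{-1}W\big]G_0 .$$

The operator $G_0$ is convolution on the circle with a bounded function that has one jump, so the second term has a continuous kernel. Away from poles, $\tilde r_k$ is therefore bounded, and it is continuous in all variables and parameters off the lines $x-y\in p\mathbb Z$.

The function $r_k=e^{ik(x-y)}\tilde r_k$ is meromorphic and $q$-periodic in $k$. Applying $\omega-H$ in $x$ gives point masses $e^{iknp}$ at $x=y+np$.

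Let $\lambda=-\Lambda_0''(k_0)/2$. In a fixed narrow strip $|\operatorname{Im}k|\le\gamma$, admissibility leaves three poles modulo $q$. One is a real pole $k_r$ near $k_1$. The others are $k_\pm=k_*\pm i\epsilon$, with

$$\lambda\epsilon^2\sim\omega-\omega_0,\qquad k_*=k_0+O(\epsilon^2),\qquad\Lambda_0'(k_\pm)=\mp2i\lambda\epsilon+O(\epsilon^2).$$

Let $w_0,w_r$ be the eigenfunctions at $k_0,k_r$ with mean square one. By simplicity, we may choose them $R$-invariant and continuous in the parameters. If $b=0$, we choose the representatives of $k_0,k_1$ so that these eigenfunctions are constant. Put $\Psi=e^{ik_rx}w_r$.

Integrating $r_k/q$ over one period in $k$, along the real axis but passing above $k_r$, gives a Green's function $G$ of $\omega-H$. Move the contour to $\operatorname{Im}k=\gamma$ for $x>y$, and to $\operatorname{Im}k=-\gamma$ for $x<y$. The residues give $G=G_1+G_2$, where

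$$G_1=\frac{e^{ik_*(x-y)-\epsilon|x-y|}}{2\lambda\epsilon}\Big(w_0(x)\overline{w_0(y)}+O(\epsilon)\Big)+O(e^{-\gamma|x-y|}),\qquad G_2=\frac{i\,\mathbf 1_{x<y}}{\Lambda_1'(k_r)}\Psi(x)\overline{\Psi(y)}.$$

We have $\overline{r_k(y,x)}=\overline{r_k(-x,-y)}=r_{\bar k}(x,y)$. Each of these two operations moves the contour below $k_r$, and so changes $G$ by $-i\Psi(x)\overline{\Psi(y)}/\Lambda_1'(k_r)$. Each changes $G_2$ by the same amount. Hence $G_1$ is Hermitian and commutes with $R$. It also commutes with translation by a period, because $G$ and $G_2$ do.

Finally, put $X=\epsilon x$, $Y=\epsilon y$ and

$$w=\frac{\alpha w_0}{\sqrt\lambda},\quad\psi=e^{-ik_*x}\Psi,\quad K=\alpha^2\epsilon e^{-ik_*(x-y)}G_1,\quad\nu=\frac{\alpha^2}{\Lambda_1'(k_r)},\quad\Delta_*=k_r-k_*,$$

with $\alpha>0$ fixed by the normalization in (a). The equation in (c) is then $\phi=G(|\phi|^2\phi)$. A bounded solution satisfies (3) in distributions and is smooth by bootstrapping. ∎

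All these objects depend continuously on the parameters at almost every point. By dominated convergence, each contraction below is continuous in the parameters when its argument is fixed. Its fixed point is therefore continuous as well.

### B. Linearization about the envelope soliton

Let $\Gamma=(1-\partial_X^2)^{-1}$, so that $K_0f=w\,\Gamma(\bar wf)$. The function $|w|^4-1$ has a primitive of size $O(\epsilon)$. If $|F|+|F'|\le e^{-2|X|}$, integration by parts therefore gives

$$\int(|w|^4-1)F=O(\epsilon),\qquad\partial_X^n\,\Gamma\big[(|w|^4-1)F\big]=O(\epsilon e^{-|X|})\quad(n=0,1).\tag{5}$$

Let $U=\sqrt2\operatorname{sech}X$, so that $U=\Gamma U^3$, and put $\Phi_0=wU$ and $f_0=\mathcal N(\Phi_0)$. The bounded null functions of $\mathcal L=1-\partial_X^2-\mathcal N'(U)$ are the real combinations of $e_1=U'$ and $e_2=iU$. Indeed, the real and imaginary parts solve second-order equations whose other solutions grow exponentially. Define

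$$\eta_n=\frac{U^2e_n}{\langle U^2e_n,e_n\rangle},\qquad\ell_n(h)=\langle h,we_n\rangle,\qquad\Pi h=|w|^2w\sum_{n=1}^2\ell_n(h)\eta_n,$$

$$M=1-\mathcal N'(\Phi_0)K_0+\Pi .$$

We work in the spaces with norm $\|h\|=\int m|h|$. The weight is $m=e^{|X|}$ for one pulse and $m=\max(1,e^X)$ for two. In both cases,

$$|Kh|\lesssim\|h\|/m,\qquad|(K-K_0)h|\lesssim\epsilon\|h\|/m.\tag{6}$$

**Lemma 2.** *For small $\epsilon$ and either weight, $M$ has a uniformly bounded inverse, and*

$$\langle Mh,we_1\rangle=\ell_1(h)+O(\epsilon\|h\|).\tag{7}$$

*Proof.* For $y\in W^{1,\infty}$ let $Qy=\mathcal N'(U)y-\sum_n\langle y,(1-\partial_X^2)e_n\rangle\eta_n$. Then $M=1-\mathsf A\mathsf B$, where $\mathsf Bh=\Gamma(\bar wh)$ and $\mathsf Ay=|w|^2w\,Qy$. These are uniformly bounded maps to and from $W^{1,\infty}$. By (5), $\mathsf B\mathsf A=\Gamma Q+O(\epsilon)$ in operator norm.

The operator $\Gamma Q$ is compact on $W^{1,\infty}$, since it gains a derivative and exponential decay. If $y=\Gamma Qy$, then

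$$\mathcal Ly+\sum_n\langle y,(1-\partial_X^2)e_n\rangle\eta_n=0 .$$

Pairing with $e_1$ and $e_2$ shows that both coefficients vanish. Thus $y$ is a combination of $e_1,e_2$ with $\langle y,(1-\partial_X^2)y\rangle=0$, so $y=0$. Hence $1-\Gamma Q$ is invertible, and $M^{-1}=1+\mathsf A(1-\mathsf B\mathsf A)^{-1}\mathsf B$ is uniformly bounded.

By (5), $K_0\mathcal N'(\Phi_0)(we_1)=we_1+O(\epsilon)$ and $\langle\Pi h,we_1\rangle=\ell_1(h)+O(\epsilon\|h\|)$. Since $K_0$ and $\mathcal N'(\Phi_0)$ are symmetric, (7) follows. ∎

### C. A single pulse

We first allow a jump at the center of the pulse. To this end we replace $V$ by

$$V_0f(X)=i\epsilon\nu\,\psi(X)\int_X^{\operatorname{sgn}(X)\infty}\bar\psi f .$$

**Lemma 3.** *For small $\epsilon$ there is an $R$-invariant solution of $f_*=\mathcal N(\Phi_*)$, $\Phi_*=(K+V_0)f_*$, with $|\Phi_*-\Phi_0|\lesssim\epsilon e^{-|X|}$. The number $\rho=\int\bar\psi f_*$ is real, bounded and continuous in the parameters, and*

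$$(K+V)f_*=\Phi_*+i\epsilon\nu\rho\,\psi\,\mathbf 1_{X<0}.\tag{8}$$

*Proof.* Take $m=e^{|X|}$. The operators $K$, $V_0$, $\mathcal N$ and $M$ commute with $R$. The operator $\Pi$ vanishes on $R$-invariant functions, because $R(we_n)=-we_n$. For $f_*=f_0+h$ with $Rh=h$, the equation is therefore

$$Mh=\mathcal N\big((K+V_0)(f_0+h)\big)-\mathcal N(\Phi_0)-\mathcal N'(\Phi_0)K_0h .$$

By (5), (6) and $|V_0f|\lesssim\epsilon\|f\|/m$, we have $(K+V_0)(f_0+h)=\Phi_0+K_0h+O(\epsilon/m)$. On a ball of radius $r\le1$, the right side thus has norm $O(\epsilon+r^2)$ and Lipschitz constant $O(\epsilon+r)$. Lemma 2 gives a fixed point with $\|h\|\lesssim\epsilon$. The number $\rho$ is real because $\psi$ and $f_*$ are $R$-invariant, and (8) follows from the definitions. ∎

If $\rho=0$, Lemma 1(c) shows that the single pulse is a solitary wave. Otherwise it sheds a tail of amplitude proportional to $\epsilon|\rho|$. We will use no information on the size of $\rho$ beyond its boundedness.

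### D. A pair of pulses

Suppose $\rho\neq0$. We place a mirror image of the pulse at distance $d$, a period, with relative phase $\beta$. Put

$$S=\frac{\epsilon d}{2},\qquad\delta=e^{-2S},\qquad\chi=\mathbf 1_{X>-S},\qquad R_Sf(X)=\overline{f(-2S-X)}.$$

We restrict the overlap $\delta$ to the window

$$\epsilon^{3/2}\rho^2\le\delta\le\epsilon^{1/2}|\rho|.\tag{9}$$

In this window the quantity $\sigma=\delta+\epsilon|\rho|$ satisfies

$$\sigma=o(|\rho|),\qquad\sigma=o(\delta^{1/2}),\qquad(1+S)\delta=o(1).\tag{10}$$

For $f=f_*+h$, consider the half-line problem

$$f=\chi\big(\mathcal N(\Phi)-\Pi h\big),\qquad\Phi=(K+V)(\chi f)+I,\qquad I=e^{-i\beta}KR_S(\chi f).\tag{11}$$

From now on $m=\max(1,e^X)$, so that $|Vh|\lesssim\epsilon\|h\|/m$.

**Lemma 4.** *For small $\epsilon$, all real $\beta$ and all parameters satisfying (9), problem (11) has a solution with $\|h\|\lesssim\sigma$. It depends continuously on $\beta$, $d$ and the other parameters.*

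*Proof.* We work in the ball $\|h\|\le B\sigma$, choosing first $B$ large and then $\epsilon$ small. All pointwise bounds are for $X>-S$. By Lemma 3 and (10),

$$\int_{-S}^\infty e^{-Y}|f-f_0|\,dY\lesssim\epsilon+\delta^{-1/2}\|h\|=o(1).\tag{12}$$

For $X,Y>-S$ we have $K_0(X,-2S-Y)=\frac12\delta e^{-X-Y}w(X)w(Y)$. Also $\int e^{-Y}U^3=4\sqrt2$. Lemma 1(b), (5) and (12) then give

$$I=2\sqrt2\,\delta e^{-X}\big(e^{-i\beta}w+o(1)\big).\tag{13}$$

By (8), $\Phi=\Phi_*+v$, where

$$v=(K+V)(\chi h)-K\big((1-\chi)f_*\big)+i\epsilon\nu\rho\,\psi\mathbf 1_{X<0}+I .$$

Since $\|(1-\chi)f_*\|\lesssim\delta^{3/2}$ and $\delta^{1/2}e^{-X}\le1/m$,

$$|v|\lesssim B\sigma/m+\delta e^{-X}\lesssim\delta^{1/2}/m.\tag{14}$$

Changing $h$ by $h'$ changes $I$ by $O(\delta^{1/2}e^{-X}\|h'\|)$, and changes $v$ by $O(\|h'\|/m)$.

Equation (11) is equivalent to

$$Mh=\chi\mathcal N'(\Phi_0)I+\mathcal E_1+\mathcal E_2+\mathcal E_3+\mathcal E_4,\tag{15}$$

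where

$$\begin{aligned}
\mathcal E_1&=-(1-\chi)\big(f_*-\Pi h+\mathcal N'(\Phi_0)K_0h\big),\\
\mathcal E_2&=\chi\big(\mathcal N(\Phi_*+v)-\mathcal N(\Phi_*)-\mathcal N'(\Phi_*)v\big),\\
\mathcal E_3&=\chi\big(\mathcal N'(\Phi_*)-\mathcal N'(\Phi_0)\big)v,\\
\mathcal E_4&=\chi\,\mathcal N'(\Phi_0)(v-I-K_0h).
\end{aligned}$$

We bound the norm of each term and its Lipschitz constant in $h$.

- The term $\chi\mathcal N'(\Phi_0)I$ has norm $O(\delta)$ and Lipschitz constant $O(\delta^{1/2})$.
- The term $\mathcal E_1$ has norm $O(\delta^{3/2}+\delta\|h\|)$ and Lipschitz constant $O(\delta)$.
- We have $|\mathcal E_2|\lesssim e^{-|X|}|v|^2+|v|^3$. By (14) and (10), its norm is $O(B^2\sigma^2+\delta^{3/2}+SB^3\sigma^3)=o(\sigma)$. Its Lipschitz constant is $O(\delta^{1/2}+S\delta)$.
- We have $|\mathcal E_3|\lesssim\epsilon e^{-2|X|}|v|$. Its norm is $o(\sigma)$ and its Lipschitz constant is $O(\epsilon)$.
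- The part of $v-I-K_0h$ that depends on $h$ is $(K-K_0+V)(\chi h)-K_0((1-\chi)h)$, which is $O\big((\epsilon/m+\delta^{1/2}e^{-X})\|h\|\big)$. So $\mathcal E_4$ has norm $O(\epsilon|\rho|)+o(\sigma)$ and Lipschitz constant $O(\epsilon+\delta^{1/2})$.

In particular,

$$\|\mathcal E_1+\mathcal E_2+\mathcal E_3+\mathcal E_4\|=O(\epsilon|\rho|)+o(\delta).\tag{16}$$

The right side of (15) therefore has norm $O(\sigma)$, with a constant independent of $B$, and Lipschitz constant $o(1)$. By Lemma 2, for large $B$ equation (15) defines a contraction of the ball into the ball of half its radius. ∎

Three real conditions remain: two to remove $\Pi h$, and one to remove the tail.

**Lemma 5.** *In the window (9) there are continuous functions $E$ (complex) and $T$ (real) such that*

$$\operatorname{Re}E=16\delta\cos\beta+o(\delta)+O(\epsilon|\rho|),\tag{17}$$

$$\operatorname{Im}E=-16\delta\sin\beta+o(\delta)+\tfrac12\epsilon\nu\rho^2\big(1+o(1)\big),\tag{18}$$

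$$T=\cos\Theta+o(1),\qquad\Theta=\tfrac12(\beta-\Delta_*d).\tag{19}$$

*If $E=T=0$, then (3) has a two-pulse solitary wave of power $O(\epsilon)$.*

*Proof.* Let $A=\int\bar\psi f$. By (10), $A=\rho+O(\sigma)=\rho(1+o(1))$. Define

$$E=\ell_1(h)+i\,\langle\chi\Pi h,i\Phi\rangle,\qquad T=\operatorname{Re}\big(e^{i\Theta}A\big)/\rho .$$

Then (19) is immediate.

To obtain (17), pair (15) with $we_1$ and use (7) and (16). By (13) and (5), the main term is

$$\big\langle\chi I,|w|^2w\,(U^3)'\big\rangle=2\sqrt2\,\delta\cos\beta\int e^{-X}(U^3)'+o(\delta)=16\delta\cos\beta+o(\delta).$$

Equation (18) is the power balance. Since $\langle\chi\mathcal N(\Phi),i\Phi\rangle=0$ and $f=\chi f$, equation (11) gives

$$\operatorname{Im}E=-\langle f,iKf\rangle-\langle f,iVf\rangle-\langle f,iI\rangle .$$

The first term vanishes because $K$ is Hermitian. The second is exactly

$$\epsilon\nu\operatorname{Re}\iint_{X<Y}\overline{(\bar\psi f)(X)}\,(\bar\psi f)(Y)\,dX\,dY=\tfrac12\epsilon\nu|A|^2 .$$

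The third is $-16\delta\sin\beta+o(\delta)$, by (5), (12) and (13). This proves (18).

Now suppose $E=T=0$. The number $\operatorname{Im}E$ is a linear combination of $\ell_1(h)$ and $\ell_2(h)$. The coefficient of $\ell_2(h)$ is $\langle\chi|w|^2w\eta_2,i\Phi\rangle=1+o(1)$. Hence $\Pi h=0$ and $f=\chi\mathcal N(\Phi)$.

Put $F=e^{i\beta/2}f+e^{-i\beta/2}R_Sf$, so that $R_SF=F$, and let $\widehat\Phi=(K+V)F$. On $X>-S$ we have $\widehat\Phi=e^{i\beta/2}\Phi$, and therefore $F=\mathcal N(\widehat\Phi)$ there. By Lemma 1(a),

$$\int\bar\psi F=e^{i\beta/2}A+e^{-i\beta/2+i\Delta_*d}\bar A=2\rho\,e^{i\Delta_*d/2}\,T=0 .$$

The operator $K$ commutes with $R_S$, and $R_SVR_SF=VF-i\epsilon\nu\psi\int\bar\psi F$. It follows that $R_S\widehat\Phi=\widehat\Phi$, so $F=\mathcal N(\widehat\Phi)$ on the whole line. Lemma 1(c) now gives a solution of (3).

Finally, on $X>-S$ we have $|\Phi-wU|\lesssim\epsilon e^{-|X|}+\delta^{1/2}/m$. The solution thus has two pulses and decays like $e^{-\epsilon|x|}$. Its power is $O(\epsilon(1+S\delta))=O(\epsilon)$. ∎

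### E. Cancellation of the tails

We use the Leray–Schauder continuation theorem [21] in the following form. Let $\mathcal D$ be a closed rectangle, and let $F:\mathcal D\times[0,1]\to\mathbb C$ be continuous with no zero on $\partial\mathcal D\times[0,1]$. If $F(\cdot,0)$ has nonzero winding number along $\partial\mathcal D$, then a connected set of zeros meets both $\mathcal D\times\{0\}$ and $\mathcal D\times\{1\}$.

*Proof of Theorem 3.* Fix any sufficiently small $t_0>0$. If $\rho$ vanishes at a point with $0<t\le t_0$, the single pulse is the required wave. Assume from now on that it does not.

In case (i), fix a large period $d$. In case (ii), freeze the coefficients at their values for $\mu=0$ and put $d=(1+\mu)d_0$, with $d_0$ large. By compactness, we can take these distances so large that $\delta<\epsilon^{3/2}\rho^2$ at $t=t_0$ for every $\mu$. On the other hand, $\delta\to1$ as $t\to0$, so $\delta>\epsilon^{1/2}|\rho|$ for all sufficiently small $t$.

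Let $\mathcal D=\{-\pi/2\le\beta\le3\pi/2,\ 0\le t\le t_0\}$. Inside the window (9), formulas (17) and (18) give three facts.

1. If $\beta=-\pi/2$ or $\beta=3\pi/2$, then $\operatorname{Im}E>0$.
2. If $\delta\le2\epsilon^{3/2}\rho^2$, then $\operatorname{Im}E>0$.
3. If $\delta\ge\frac12\epsilon^{1/2}|\rho|$, then $E=16\delta(e^{-i\beta}+o(1))$, so $\operatorname{Re}(e^{i\beta}E)>0$.

The zones in facts 2 and 3 are disjoint. Choose continuous cutoffs $\theta_\pm$ with values in $[0,1]$ as follows. Let $\theta_-=1$ for $\delta\le\epsilon^{3/2}\rho^2$ and $\theta_-=0$ for $\delta\ge2\epsilon^{3/2}\rho^2$. Let $\theta_+=0$ for $\delta\le\frac12\epsilon^{1/2}|\rho|$ and $\theta_+=1$ for $\delta\ge\epsilon^{1/2}|\rho|$. Then

$$\widetilde E=i\theta_-+(1-\theta_--\theta_+)E+\theta_+e^{-i\beta}$$

extends continuously to $\mathcal D\times[0,1]$. By facts 2 and 3, every zero of $\widetilde E$ lies in the window and is a zero of $E$.

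On the side $t=0$ of $\mathcal D$ we have $\widetilde E=e^{-i\beta}$, which circles the origin once. On the other three sides $\operatorname{Im}\widetilde E>0$. The winding number is therefore $\pm1$, and a connected set $Z$ of zeros of $E$ joins $\mu=0$ to $\mu=1$.

Compare the values of $\Delta_*d$ at the two ends of $Z$. Since $t_0$ is small, they differ by at least $\frac12|\Delta(0,1)-\Delta(0,0)|\,d$ in case (i). In case (ii) they differ by at least $\frac12|\Delta(0,0)|\,d_0$, and $\Delta\ne0$ by admissibility. The phase $\beta$ stays in a fixed interval. So for large $d$ or $d_0$, the range of $\Theta$ on $Z$ contains an interval of length $2\pi$. By (19), $T$ takes both signs on $Z$, and hence vanishes somewhere on $Z$. Lemma 5 completes the proof. ∎

## IV. Parameter Regimes

It remains to examine the linear operator (4). By reflection we may take $c>0$ throughout this section.

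### A. The uniform array

*Proof of Theorem 2.* For $b=0$ the eigenvalues are $\Lambda(k+lq)$, where $\Lambda(k)=2a(\cos k-sk)$ and $s=c/2a\in(0,1)$. Put $h_s=\sqrt{1-s^2}+s\arcsin s$. There is a nondegenerate local maximum $\omega_0=2ah_s$ at $k_0=-\arcsin s$, and $\Lambda<\omega_0$ to its right.

Moving left from $k_0$, the function falls to a local minimum and then rises to a higher maximum at $k_0-2\pi$. On the way it crosses the level $\omega_0$ once, transversally, at a point $k_1$. The next minimum has value $2a(3\pi s-h_s)$, and all further minima are higher. So there is no other solution of $\Lambda=\omega_0$ exactly when $h_s/s<3\pi/2$. Since $h_s/s$ is decreasing, this means $s>s_*$, the single-resonance range also noted in [4].

Here $0<|\Delta|<2\pi$, and $\Delta\to0$ as $s\to1$. The triple $(a,0,\omega_0)$ is admissible whenever $s_*<s<1$ and $\Delta\notin q\mathbb Z$. When $C=0$ we are free to take $q=2\pi$. Theorem 3(ii), with $\omega=\omega_0+t$, gives the result. ∎

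### B. Density of parameters

**Lemma 6.** *The Jacobian of $(\omega_0,\Delta)$ with respect to $(a,b)$ is nonzero on a dense open subset of $\mathcal A_N$.*

*Proof.* The Jacobian is analytic and $\mathcal A_N$ is connected, so it suffices to find one point where it is nonzero. Put $k=\xi-\pi/2$ and $\xi_l=\xi+lq$. The matrix $\mathcal H(\xi)=H(k)-\pi c/2$ has entries

$$\mathcal H_{ll}=2a\sin\xi_l-c\xi_l,\qquad\mathcal H_{l,l+1}=\mathcal H_{l+1,l}=b\sin(\xi_l+\tfrac q2),\tag{20}$$

and $cq=1$. At $(\xi,a,b)=(0,c/2,0)$ the eigenvalue $0$ is simple. Its continuation $\Lambda$ is odd in $\xi$, by the symmetry $l\mapsto-l$. It is even in $b$, by the symmetry $v_l\mapsto(-1)^lv_l$. Second-order perturbation theory gives

$$\Lambda=2a\sin\xi-c\xi+b^2\big[F(\tfrac q2+\xi)-F(\tfrac q2-\xi)\big]+O(b^4),\qquad F(y)=\frac{\sin^2y}{1-\kappa\cos y},$$

with $\kappa=4a\sin(q/2)$.

Write $\Lambda=\lambda_1\xi-\lambda_3\xi^3+O(\xi^5)$. At the base point, $\lambda_1=0$ and $\lambda_3=c/6$. The Jacobian of $(\lambda_1,6\lambda_3)$ with respect to $(a,b^2)$ is there $-4(F'+F''')(q/2)$, and

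$$F'+F'''=\frac{6(\kappa^2-1)(\cos y-\kappa)\sin y}{(1-\kappa\cos y)^4}.$$

This is nonzero at $y=q/2$, because $|\cos(q/2)|=\frac12$ and $|\kappa|=3\sqrt3/(2\pi|N|)\notin\{\frac12,1\}$. So $(\lambda_1,\lambda_3)$ can replace $(a,b^2)$ as local coordinates.

For small $\lambda_1>0$, the substitution $\xi=\sqrt{\lambda_1}\,\eta$ gives $\Lambda=\lambda_1^{3/2}(\eta-\lambda_3\eta^3+O(\lambda_1))$. Hence

$$|\Delta|=\sqrt{3\lambda_1/\lambda_3}\,\big(1+O(\lambda_1)\big),\qquad\omega_0-\frac{\pi c}2=\frac{2\lambda_1^{3/2}}{3\sqrt{3\lambda_3}}\big(1+O(\lambda_1)\big),$$

with remainders analytic in $(\lambda_1,\lambda_3)$. The Jacobian of the logarithms of these two quantities with respect to $(\log\lambda_1,\log\lambda_3)$ is $\frac12+O(\lambda_1)$. We obtain the required point of $\mathcal A_N$ by taking $a$ slightly above $c/2$ and then $b\ne0$ small. ∎

*Proof of the density statement in Theorem 1.* Over any nonempty open subset of $\Omega_N$, Lemma 6 provides a patch of $\mathcal A_N$ on which $(\omega_0,\Delta)$ are coordinates. Choose a point $(\omega,\Delta_0)$ of the patch with $\omega$ rational. For small $r>0$, the square

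$$(\omega_0,\Delta)=(\omega-rt,\ \Delta_0+r\mu),\qquad(t,\mu)\in[0,1]^2,$$

lies in the patch. Apply Theorem 3(i) with this constant $\omega$. ∎

### C. Fast modulation

*Proof of Theorem 1(b).* Let $s=c/2a\in[\frac12,\frac34]$ and $|b|\le a$, and let $|N|$, hence $q$, be large. Take $|\operatorname{Re}k|\le q/2$, $|\operatorname{Im}k|\le1$ and $|\omega/a|\le4$. The diagonal entries of $(\omega-H(k))/a$ with $l\ne0$ have modulus at least $q/2-O(1)$, while the off-diagonal entries are bounded. Eliminating these components reduces the eigenvalue problem to one scalar equation,

$$\omega/a=2(\cos k-sk)+O(1/q),$$

whose remainder is analytic in $(k,\omega/a)$. By Cauchy's estimates, the nondegenerate maximum and the single transversal crossing of Section IV A persist, and no other crossing appears.

These admissible triples are connected to $b=0$. From there they are connected to $s$ near $1$, because $|\Delta|<2\pi<q$ along the way. Thus $\Omega_N$ contains all parameters with $\frac23|c|\le a\le|c|$ and $|b|\le a$. For $N$ of either fixed sign, these intervals in $a$ eventually overlap and cover an interval $(0,a_*)$. The condition $|b|\le a$ holds whenever $J_0,C\ge0$. ∎

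### D. The reference parameters

*Proof of Theorem 1(a).* Here $c=3/(2\pi)$ and $q=2\pi/3$, and the point in question is $(a,b)=(\frac14,\frac15)$.

For $b=0$ and $c/2<a\le\frac14$, diagonal entries of (20) at distance $l\neq0$ differ by at least $|l|-4a|\sin(l\pi/3)|>0$. So $\Delta\notin q\mathbb Z$, and by Section IV A this segment lies in $\mathcal A_1$. We now fix $a=\frac14$ and show that admissibility continues along $0\le b\le\frac15$. All decimals below come from evaluating elementary functions.

**Step 1: a local maximum.** For $b>0$ and $0<\xi<\pi/3$, no off-diagonal entry of (20) vanishes. The Wronskian of two $\ell^2$ eigenvectors with the same eigenvalue is constant and tends to zero, so all eigenvalues are simple. At $\xi=0$ and $\xi=\pi/3$ the matrix splits into $3\times3$ blocks. Its spectra there are, respectively,

$$3\mathbb Z+\Big\{0,\pm\sqrt{(1-\tfrac{\sqrt3}4)^2+\tfrac32b^2}\Big\},\qquad3\mathbb Z-\tfrac32+\Big\{0,\pm\sqrt{(1+\tfrac{\sqrt3}4)^2+\tfrac32b^2}\Big\}.$$

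Both square roots lie in $(0,\frac32)$. So these eigenvalues are also simple, and $0$ is not an eigenvalue at $\xi=\pi/3$. The branch $\frac12\sin\xi-c\xi$ therefore continues to an analytic simple eigenvalue $\Lambda(\xi)$ on $[0,\frac\pi3]$ for all $b\in[0,\frac15]$, with $\Lambda(0)=0$ and $\Lambda(\pi/3)<0$.

At $\xi=0$ the eigenvector is $(v_{-1},v_0,v_1)=(\tau,1,\tau)$, with $\tau=2\sqrt3\,b/(4-\sqrt3)$. Hence

$$(1+2\tau^2)\Lambda'(0)=\tfrac12-c+2b\tau-2(c+\tfrac14)\tau^2\ge0.022-0.35\,b^2>0 .$$

So $\Lambda$ attains a positive maximum $\varpi_0$ at an interior point $\xi_0$.

**Step 2: $\varpi_0<0.06$.** On $3$-periodic functions, $H'(k)+c$ acts on the values at $x,x+1,x+2$ as a Hermitian $3\times3$ matrix with zero diagonal. Its off-diagonal entries have moduli $j(x+\frac12)$, $j(x+\frac32)$ and $j(x+\frac52)$. Their squares sum to $3a^2+\frac32b^2$, and their product is at most $a^3-\frac34ab^2+\frac14b^3$. For $\lambda\ge0.5345$ the characteristic polynomial is therefore at least

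$$\lambda^3-3a^2\lambda-2a^3-\tfrac32b^2(\lambda-a)-\tfrac12b^3\ \ge\ \lambda^3-0.2475\lambda-0.02025\ >\ 0 .$$

Thus $\Lambda'\le0.5345-c$, and $\varpi_0\le(0.5345-c)\pi/3<0.06$.

**Step 3: invertibility on two lines.** Let $\gamma=\ln10$ and $0\le\varpi\le0.06$. We claim that $\varpi-\mathcal H(\xi)$ is invertible when $\operatorname{Im}\xi=\pm\gamma$. By conjugation and periodicity, we may take $\operatorname{Im}\xi=\gamma$ and $|\operatorname{Re}\xi|\le\pi/3$.

The off-diagonal entries have modulus at most $b\cosh\gamma\le1.01$. Since $\frac12\sin(x+i\gamma)=\frac{5i}2e^{-ix}-\frac i{40}e^{ix}$, the $l$th diagonal entry has modulus at least $D(\operatorname{Re}\xi_l)-0.085$, where

$$D(x)=\big|\,(cx-\tfrac52\sin x)+i\,(c\gamma-\tfrac52\cos x)\,\big|,\qquad c\gamma=1.0994\ldots$$

The function $D$ is even. The numbers $|\operatorname{Re}\xi_l|$ fall one in each interval $I_n=[n\pi/3,(n+1)\pi/3]$, $n\ge0$, and we relabel the rows by $n$. Row $0$ then has neighbors $1$ and $2$, row $1$ has neighbors $0$ and $3$, and row $n\ge2$ has neighbors $n\pm2$. The table gives lower bounds $D_n$ for $D$ on $I_n$, together with weights $y_n$.

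| $n$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | $\ge10$ |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $D_n$ | 1.40 | 1.67 | 2.62 | 3.89 | 4.16 | 3 | 1.33 | 1.16 | 2.98 | 4.5 | 3.5 |
| $y_n$ | 100 | 82 | 48 | 27 | 19 | 19 | 26 | 26 | 12 | 8 | 8 |

The bounds $D_n$ are obtained as follows.

- We have $D^2=c^2(x^2+\gamma^2)+\frac{25}4-5c(x\sin x+\gamma\cos x)$. This increases on $[0,4\pi/3]$, where $x\cos x\le(\gamma-1)\sin x$. The left endpoints give $D_0,\dots,D_3$.
- On $I_4$, the real part $cx-\frac52\sin x$ is at least $2+\frac54\sqrt3$.
- On $I_5\cup I_6$, the real part decreases. The right endpoints give $D_5$ and $D_6$.
- On $I_7$, we use $D\ge c|x+i\gamma|-\frac52$.
- On $I_8$, the real part is at least $4-\frac54\sqrt3$ and the imaginary part is at least $c\gamma+\frac54$.
- The real part is at least $4.5$ on $[3\pi,4\pi]$, and at least $3.5$ beyond.

In every row, $(D_n-0.085)\,y_n$ exceeds $1.01$ times the sum of the two neighboring weights. For a nonzero null vector $v\in\ell^2$, the row in which $|v_n|/y_n$ is largest would give a contradiction. Since the resolvent is compact, the claim follows.

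**Step 4: counting resonances.** We use the operator Rouché theorem [22]. For an analytic Fredholm family, the total multiplicity of the points of non-invertibility in a compact region is constant under deformations that keep the family invertible on the boundary. By Step 3, this count on the cylinder $\{|\operatorname{Im}\xi|\le\gamma\}/q\mathbb Z$ equals its value at $b=\varpi=0$. That value is the number of roots of $\sin\xi=3\xi/\pi$ with $|\operatorname{Im}\xi|<\gamma$.

The real roots are $0$ and $\pm\pi/6$, and they are simple. A nonreal root $x+iy$, with $x\ge0$ by symmetry, would satisfy

$$\sin x\cosh y=3x/\pi,\qquad\cos x\sinh y=3y/\pi .$$

These force $x>0$, $\sin x>0$, $\cos x>0$ and $x\le\frac\pi3\cosh\gamma<2\pi$, so $x\in(0,\pi/2)$. Dividing the two equations gives $\tan x/x=\tanh y/y<1$, which is impossible. The count is therefore three.

Now take $\varpi=\varpi_0$. The multiplicity at $\xi_0$ is the order of the zero of $\varpi_0-\Lambda$. This order is even, so it equals two, and $\Lambda''(\xi_0)<0$. There is exactly one further point modulo $q$, and it has multiplicity one. It is real, by conjugation symmetry, so it corresponds to a simple eigenvalue with nonzero slope.

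Hence $(\frac14,b,\frac34+\varpi_0)$ is admissible. It depends continuously on $b$, so it lies in $\mathcal A_1$ for all $b\in[0,\frac15]$. ∎

## V. Conclusions and Future Directions

We have proved that the periodically modulated waveguide array of [13] supports exponentially localized traveling waves that recur exactly after an integer number of periods. The parameters for which this happens are dense in an open region, which includes the reference point of [13] and all sufficiently fast modulations. For the standard cubic DNLS equation, we obtained infinitely many exactly localized traveling waves at every speed in the single-resonance range.

Several questions remain open.

- The proof does not decide whether a given wave has one pulse or two. For the uniform array, the formal calculation in [4] indicates that $\rho\ne0$, and hence two pulses.
- For the modulated array we obtain a dense set of parameters, and we do not assert existence at a prescribed pair $(J_0,C)$ with $C\neq0$. An asymptotic formula for $\rho$ might give this when the frequency is left free.
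- The narrow waves computed in [13] lie outside our small-amplitude analysis, and their existence remains a numerical observation. A stability theorem is lacking for both families.
- When several wavenumbers resonate, as they do at low speeds, several tails must cancel at once. The present argument does not cover that case.

## References

[1] P. G. Kevrekidis, *The Discrete Nonlinear Schrödinger Equation* (Springer, 2009).

[2] A. R. Champneys, B. A. Malomed, J. Yang, and D. J. Kaup, "'Embedded solitons': solitary waves in resonance with the linear spectrum," arXiv:nlin/0005056.

[3] J. Gómez-Gardeñes, F. Falo, and L. M. Floría, "Mobile localization in nonlinear Schrödinger lattices," arXiv:cond-mat/0410727.

[4] O. F. Oxtoby and I. V. Barashenkov, Phys. Rev. E **76**, 036603 (2007).

[5] J. Bernier and E. Faou, "Existence and stability of traveling waves for discrete nonlinear Schrödinger equations over long times," arXiv:1805.03578.

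[6] D. E. Pelinovsky and V. M. Rothos, Physica D **202**, 16 (2005).

[7] M. Klauder, E. W. Laedke, K. H. Spatschek, and S. K. Turitsyn, Phys. Rev. E **47**, R3844 (1993).

[8] D. C. Calvo and T. R. Akylas, Physica D **101**, 270 (1997).

[9] D. E. Pelinovsky, T. R. O. Melvin, and A. R. Champneys, Physica D **236**, 22 (2007).

[10] M. Jürgensen, S. Mukherjee, and M. C. Rechtsman, Nature **596**, 63 (2021).

[11] M. Jürgensen and M. C. Rechtsman, Phys. Rev. Lett. **128**, 113901 (2022).

[12] Q. Fu, P. Wang, Y. V. Kartashov, V. V. Konotop, and F. Ye, "Nonlinear Thouless pumping: solitons and transport breakdown," arXiv:2110.14472.

[13] R. Parker, J. Cuevas-Maraver, P. G. Kevrekidis, and A. Aceves, "Standing and traveling waves in a model of periodically modulated one-dimensional waveguide arrays," arXiv:2301.07631.

[14] K. Kolossovski, A. R. Champneys, A. V. Buryak, and R. A. Sammut, Physica D **171**, 153 (2002).

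[15] X.-B. Lin, Proc. Roy. Soc. Edinburgh A **116**, 295 (1990).

[16] A. Mielke, P. Holmes, and O. O'Reilly, J. Dynam. Differential Equations **4**, 95 (1992).

[17] T. Jézéquel, P. Bernard, and É. Lombardi, "Homoclinic orbits with many loops near a $0^2i\omega$ resonant fixed point of Hamiltonian systems," arXiv:1401.1509.

[18] I. Baldomá, M. Guardia, and D. E. Pelinovsky, "On a countable sequence of homoclinic orbits arising near a saddle-center point," arXiv:2412.01563.

[19] I. Baldomá, M. Giralt, and M. Guardia, "Coorbital homoclinic and chaotic dynamics in the restricted 3-body problem," preprint (2023).

[20] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed. (Springer, 1976), Chap. VII.

[21] J. Leray and J. Schauder, Ann. Sci. École Norm. Sup. **51**, 45 (1934).

[22] I. C. Gohberg and E. I. Sigal, Math. USSR-Sb. **13**, 603 (1971).
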